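\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Sp{\mathbb S}
\def\Hy{\mathbb H}
\def\cR{\mathcal R}
\def\cT{\mathcal T}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Int}{Int}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Negative Ricci and almost nonpositive sectional curvature]{Negative Ricci curvature\\ with almost nonpositive sectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every closed manifold of dimension three or at least five carries, for every $\epsilon>0$, a metric with Ricci curvature at most $-1$ and sectional curvature at most $\epsilon$. In these dimensions, this strengthens the existence theorems of Gao--Yau and Lohkamp for negative Ricci curvature. On the three-sphere we also control the diameter, which disproves a conjecture of Kloeckner and Kuperberg.
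\end{abstract}

\maketitle

\section{Introduction}

Riemannian metrics on a manifold are sections of a fiber bundle, and an inequality on their curvature is a second-order partial differential relation for these sections. Some of these relations can be solved on every manifold, while others severely restrict the topology. Upper curvature bounds provide examples of both kinds. In dimension at least $3$, the scalar curvature can be lowered almost at will, by a theorem of Lohkamp \cite{L99} that Aliouane, Rifford and Theilli\`ere \cite{ART} recently reproved by mixed convex integration. These authors cite Lohkamp's theory of negative Ricci curvature among the results that general methods do not reach. At the other extreme, a complete manifold of nonpositive sectional curvature is covered by $\R^n$. In this paper we ask how close to this rigid relation the flexibility of negative Ricci curvature extends.\\

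Gao and Yau \cite{GY} constructed metrics of negative Ricci curvature on all closed $3$-manifolds, and Brooks \cite{Brooks} obtained uniform pinching. Lohkamp \cite{L94} then proved that every manifold of dimension $n\geq 3$ has a complete metric with $-a(n)<\Ric<-b(n)<0$. On a closed simply connected manifold, such a metric must have planes of positive curvature, and these constructions do not make the positive curvature small compared with the Ricci curvature. We show that it can be made arbitrarily small. We write $\cR$ for the curvature operator, which is the identity on the unit sphere, and $\cR\leq\epsilon$ when all its eigenvalues are at most $\epsilon$. This inequality implies $\sec\leq\epsilon$.

\begin{theorem}\label{THMmain}
Let $M$ be a connected smooth manifold without boundary, of dimension $n\geq 3$. If $n=4$, assume that $M$ is not compact. Then, for every $\epsilon>0$, there is a complete smooth Riemannian metric $g$ on $M$ such that
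\[
\Ric^g\leq -g \quad \mbox{and} \quad \cR^g\leq\epsilon .
\]
\end{theorem}

Thus the relation $\{\Ric\leq-1,\ \sec\leq 0\}$, which forces asphericity, loses all its topological consequences in these dimensions as soon as $0$ is replaced by any positive number. We know of no earlier closed simply connected manifold on which the two bounds of Theorem \ref{THMmain} had been achieved for every $\epsilon$.

A different line of work compares the sectional curvature with the diameter. Gromov \cite{Gromov} and Buser and Gromoll \cite{BG} found metrics on $\Sp^3$ with $\sec\cdot\diam^2\leq\epsilon$, and Bavard \cite{Bavard} treated general $3$-manifolds. These results give no negative bound on the Ricci curvature. Fukaya and Yamaguchi \cite{FY} showed that asphericity returns if the sectional curvature is also bounded below. Kloeckner and Kuperberg \cite[Section 3.3]{KK} conjectured that strongly negative root-Ricci curvature restores rigidity as well: a closed manifold of diameter $1$, with sufficiently small upper bound on $\sec$ and sufficiently negative root-Ricci curvature, should have a fundamental group of exponential growth. As they observe, these hypotheses hold when $\sec\leq\epsilon$ and $\Ric\leq-1/\epsilon$ with $\epsilon$ small. The following result therefore disproves the conjecture.

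\begin{theorem}\label{THMdiam}
For every $\epsilon>0$, the sphere $\Sp^3$ has a smooth Riemannian metric $g$ such that
\[
\diam(g)=1,\quad \Ric^g\leq-\epsilon^{-1}g \quad\mbox{and}\quad \cR^g\leq\epsilon .
\]
\end{theorem}

On tori, Kloeckner and Sabourau \cite{KS} give an obstruction to mixed bounds of this type when they are normalized by the diameter. Theorem \ref{THMmain} does not control the diameter, and Theorem \ref{THMdiam} concerns only the sphere. Neither theorem gives a lower curvature bound uniform in $\epsilon$, or an approximation of a given metric. We have not settled the case of closed $4$-manifolds, which may behave differently (see Remark \ref{REMfour}).\\

The proofs use neither convex integration nor Lohkamp's covering argument. A handle construction reduces Theorem \ref{THMmain} to finding suitable metrics on spheres that contain large hyperbolic balls. We obtain $\Sp^3$ by doubling a negatively curved ball whose boundary is concave and has small positive Gauss curvature. We then raise the dimension by two, by taking a product with a hyperbolic surface and removing its topology by surgery. The surface is allowed to vary slowly, so that each of its loops has a wide collar somewhere, and this makes room for the surgeries.

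Several ingredients come from earlier work. Negatively curved $3$-balls with concave boundary were discovered by Hass \cite{Hass}; what we add is the control of the intrinsic curvature of the boundary. The filling of cusps and the change of a cone angle in a wide tube are due to Gromov and Thurston \cite{GT,BH}. The smoothing of a double follows Perelman \cite{Perelman}. Changes of conformal infinity, attachment of $1$-handles and smoothing of corners under negative curvature bounds appear in the work of Wang and Zhu \cite{WZ}.\\

Section \ref{SECtools} develops the cut-and-paste operations that preserve our two curvature bounds. Section \ref{SECthree} treats the three-sphere and proves Theorem \ref{THMdiam}. Theorem \ref{THMmain} is proved in Section \ref{SECproof}. The appendices contain the curvature formulas and the proof of a lemma on hyperbolic surfaces.

\section{Cutting and pasting admissible metrics}\label{SECtools}

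In this section and in Section \ref{SECproof}, we fix $n\geq3$ and $\epsilon\in(0,1/(8n)]$, and all Riemannian manifolds have dimension at most $n$.

\subsection{Some notation}

\begin{definition}
A metric $g$ is admissible if $\cR^g\leq\epsilon$ and $\Ric^g\leq-g/4$.
\end{definition}

Products of admissible metrics are admissible. If $\cR\leq\epsilon$ and a unit vector $v$ lies in a plane of curvature at most $-1/2$, then
\begin{equation}\label{EQcrit}
\Ric(v,v)\leq-\tfrac12+(n-2)\epsilon\leq-\tfrac14 .
\end{equation}
In a warped product, it suffices to check the Ricci bound on vectors tangent to the base or to one of the fibers (see Appendix \ref{APPformulas}).

Let $W$ be a compact manifold with boundary and $t$ a defining function of $\partial W$. A metric on $\Int W$ is \emph{conformally compact} if it has the form $\bar g/t^2$, where $\bar g$ is a smooth metric on $W$ with $|dt|_{\bar g}=1$ on $\partial W$. This property does not depend on $t$, and it implies completeness. We call a metric \emph{good} if it is admissible and conformally compact.

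Let $m\geq1$, and let $\rho$ be the distance to a point of $\Hy^m$. We identify $\Hy^m$ with the interior of the hemisphere $\Sp^m_+$, whose height function is then $\tau=1/\cosh\rho$. For a manifold $(H,h)$ with $\cR^h\leq\epsilon$, consider on $\Hy^m\times H$ the metric
\begin{equation}\label{EQtube}
g_{\Hy^m}+\cosh^2\!\rho\; h=\frac{g_{\Sp^m}+h}{\tau^2}.
\end{equation}
Since $\nabla^2\cosh\rho=\cosh\rho\,g_{\Hy^m}$, formula (\ref{EQwarp}) and (\ref{EQcrit}) show that it is admissible. If $H$ is closed, it is good. We then call it the \emph{tube} $\cT^m(H,h)$, and we write $\cT^m_R(H,h)$ for the part $\{\rho\leq R\}$. A \emph{hyperbolic ball} is an isometric copy of a closed ball of $\Hy^k$ in a $k$-manifold.

\subsection{Attaching handles}

\begin{lemma}\label{LEMinfinity}
Let $g_0$ be a good metric on $\Int W$, let $g_1$ be a conformally compact metric defined near $\partial W$, and let $K\subset\Int W$ be compact. Then there is a good metric equal to $g_0$ on $K$ and to $g_1$ near $\partial W$.
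\end{lemma}

\begin{proof}[Proof of Lemma \ref{LEMinfinity}]
Write $g_i=\bar g_i/t^2$. Given small $t_0,\eta>0$, choose $\chi(t)\in[0,1]$ equal to $1$ near $0$ and to $0$ for $t\geq t_0$, with $|t\chi'|+|t^2\chi''|\leq\eta$. Define $\bar g$ by $\bar g^{-1}=(1-\chi)\bar g_0^{-1}+\chi\bar g_1^{-1}$. On $\{t\leq t_0\}$ we have $|dt|^2_{\bar g}=1+O(t_0)$ and, in fixed charts, $t|\partial\bar g|+t^2|\partial^2\bar g|=O(t_0+\eta)$. By (\ref{EQconf}), the curvature operator of $\bar g/t^2$ is $-\mathrm{Id}+O(t_0+\eta)$ there.
\end{proof}

\begin{proposition}\label{PROPhandles}
Let $W$ be a compact manifold with boundary, of dimension at least $3$. Let $W_0\subset\Int W$ be a compact submanifold of codimension $0$, possibly empty, such that every component of $W\setminus\Int W_0$ meets $\partial W$. Let $g_0$ be a good metric on $\Int W_0$, and let $K\subset\Int W_0$ be compact. Then $\Int W$ has a good metric equal to $g_0$ on $K$.
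\end{proposition}

\begin{proof}[Proof of Proposition \ref{PROPhandles}]
By the assumption on components, $W$ is obtained from $W_0$ by attaching handles of index $k<\dim W$ \cite{Milnor}. It is enough to attach one of them. A $0$-handle is a copy of hyperbolic space, so assume that $k\geq1$, and set $m=\dim W-k\geq1$.

Choose a metric $h$ on $\partial W_0$ equal to $g_{\Sp^{k-1}}+|dy|^2$ on the attaching region $\Sp^{k-1}\times\{|y|\leq1\}$, where $y\in\R^m$. By Lemma \ref{LEMinfinity}, we may assume that $g_0=(dt^2+h)/t^2$ on a collar $\{t\leq t_0\}$ disjoint from $K$, with $t_0<1$ as small as we wish. Write $(t,y)=e^{-s}\omega$ with $\omega\in\Sp^m_+$, so that $t=e^{-s}\tau$. In the region $\{e^{-s}\leq t_0\}$,
\[
g_0=\frac{g_{\Sp^m}+ds^2+e^{2s}g_{\Sp^{k-1}}}{\tau^2}.
\]
This is exactly (\ref{EQtube}), with fiber the end $ds^2+e^{2s}g_{\Sp^{k-1}}$, $s\geq s_0:=-\log t_0$.

We close up this fiber. Replace $e^s$ by a function $a(s)$ that equals $e^s$ near $s_0$, and such that $\kappa=a'/a$ decreases from $1$ to $0$ with $\kappa'\geq-\epsilon$. Then $a\geq1/t_0$, and $a$ is eventually a constant $a_1$. The curvatures are
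\[
-a''/a=-\kappa'-\kappa^2\leq\epsilon\quad\mbox{and}\quad (1-a'^2)/a^2\leq t_0^2 .
\]
Cap the resulting cylinder with a fixed metric on $D^k$ having a unit round cylindrical collar, multiplied by $a_1^2$. If $t_0$ is small, we obtain a disc $\Delta$ with $\cR\leq\epsilon$ that agrees with the original fiber near its boundary.

Now replace the region $\{e^{-s}\leq t_0\}$ by $\Sp^m_+\times\Delta$ with the metric (\ref{EQtube}). The new metric is smooth, admissible and conformally compact. The new manifold is diffeomorphic to $W_0$ with the handle attached, by a diffeomorphism that is the identity on $K$.
\end{proof}

A sufficiently wide tube can therefore be exchanged for any manifold with the same boundary.

\begin{proposition}\label{PROPreplace}
Let $\cT^m(H,h)$ be a tube of dimension at least $3$, let $W$ be a compact connected manifold with $\partial W=\Sp^{m-1}\times H$, and let $R_0>0$. The following holds for every sufficiently large $R$. If an admissible manifold contains a copy of $\cT^m_R(H,h)$, then the manifold obtained by replacing this copy with $W$ has an admissible metric that is unchanged outside $W$ and contains a hyperbolic ball of radius $R_0$.
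\end{proposition}

\begin{proof}[Proof of Proposition \ref{PROPreplace}]
Apply Proposition \ref{PROPhandles} to a ball $W_0\subset\Int W$ with its complete hyperbolic metric, and to a ball $K$ of radius $R_0$ in it. By Lemma \ref{LEMinfinity}, we may assume that the resulting good metric is that of the tube near $\partial W$, hence on $\{\rho\geq R-1\}$ for $R$ large. Cut along $\{\rho=R\}$ and glue.
\end{proof}

\subsection{Creating a wide tube in a product}

A product of two tubes contains flat planes, and Proposition \ref{PROPreplace} does not apply to it directly. The next result inserts a wide tube into such a product. As in \cite{ART}, we deform two warping functions. Here, instead of making them oscillate in opposite directions, we add the same steep function to both of their logarithms.

Let $Q$ be either $\R^2$ or the cone $\R^2/\pm1$, with coordinates $(x,y)$. We give the cone the smooth structure of a plane by doubling the polar angle.

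\begin{proposition}\label{PROPcorner}
For every $R\geq1$ there are $w,\lambda\geq1$ such that the following holds for both choices of $Q$. Let $(H_1,h_1)$ and $(H_2,h_2)$ be closed manifolds of positive dimension with $\cR\leq\epsilon$. Then $Q\times H_1\times H_2$ has a smooth admissible metric such that:
\begin{itemize}
\item[(i)] outside a compact subset of $\{x^2+y^2<w^2\}$, it equals
\begin{equation}\label{EQmodel}
dx^2+dy^2+\lambda^2\cosh^2\!x\;h_1+\lambda^2\cosh^2\!y\;h_2 ;
\end{equation}
\item[(ii)] the product of a disc centered at the origin with $H_1\times H_2$ is the tube $\cT^2_R(H_1\times H_2,h_1+h_2)$.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{PROPcorner}]
Let $2\pi\alpha$ be the cone angle of $Q$. Choose a function $a$ with $a=\sinh r$ on $[0,R+1]$, with $a'>0$ and $a''\geq-\epsilon$ everywhere, and with $a'=\alpha$ for $r\geq r_1>R+1$. The surface $B$ with metric $g_B=dr^2+a^2d\theta^2$ has curvature at most $\epsilon$. We identify $B$ with $Q$ by a radial diffeomorphism that is an isometry on $\{r\geq r_1\}$.

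Fix smooth functions $v_1,v_2\geq0$ on $B$ that vanish for $r\leq r_1$ and equal $\log\cosh x$ and $\log\cosh y$, respectively, for $r\geq r_1+1$. For a large constant $A$, choose $\phi(r)$ such that
\begin{itemize}
\item $\phi=\log\cosh r$ on $[0,R]$, and $\phi''\geq0$ on $[R,R+1]$;
\item $\phi'=A$ on $[R+1,r_1+1]$;
\item $-\epsilon\leq\phi''\leq0$ for $r\geq r_1+1$, and $\phi$ is eventually a constant $\log\lambda$.
\end{itemize}
By prolonging the interval on which $\phi'=A$, we can give $\lambda$ any sufficiently large value, so that the same $\lambda$ serves for both choices of $Q$. Set
\[
u_i=\phi+v_i,\qquad f_i=e^{u_i},\qquad g=g_B+f_1^2h_1+f_2^2h_2 .
\]
Properties (i) and (ii) hold for $w$ large. Since $f_i\geq1$, formula (\ref{EQwarp}) shows that $\cR^g\leq\epsilon$ provided that
\begin{equation}\label{EQneed}
S_i:=\nabla^2u_i+du_i^2\geq-\epsilon\,g_B\quad\mbox{and}\quad\langle\nabla u_1,\nabla u_2\rangle\geq0 .
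\end{equation}
We check (\ref{EQneed}) and the Ricci bound in three regions, using
\[
\nabla^2\phi=\phi''dr^2+\phi'\,\frac{a'}{a}\,(g_B-dr^2).
\]

For $r\leq R$, the metric is that of a tube. For $R\leq r\leq R+1$, we have $u_1=u_2=\phi$ and $S_i\geq\tanh^2\!R\;g_B\geq g_B/2$, so (\ref{EQcrit}) applies.

The annulus $R+1\leq r\leq r_1+1$, its metric and the functions $v_i$ do not depend on $A$. On this annulus, with $C$ independent of $A$,
\[
S_i\geq\tfrac12A^2dr^2+A\frac{a'}{a}(g_B-dr^2)-Cg_B,\qquad
\langle\nabla u_1,\nabla u_2\rangle\geq A^2-CA-C .
\]
We fix $A$ so large that $S_i\geq g_B$ and $\langle\nabla u_1,\nabla u_2\rangle\geq0$ there. Again (\ref{EQcrit}) applies.

For $r\geq r_1+1$, the base is flat and $\nabla^2\phi\geq-\epsilon g_B$. Set $p=\phi'\geq0$. Then $S_i=\nabla^2\phi+q_i$, where
\[
q_1=dx^2+2p\tanh x\,dx\,dr+p^2dr^2,\qquad q_2=dy^2+2p\tanh y\,dy\,dr+p^2dr^2
\]
are nonnegative forms. The vector $\xi=(\tanh x,\tanh y)$ has a nonnegative radial component $\xi_r$, so $\langle\nabla u_1,\nabla u_2\rangle=p^2+p\,\xi_r\geq0$. This proves (\ref{EQneed}). Since $q_1(\partial_x,\partial_x)\geq1$ and $q_2(\partial_y,\partial_y)\geq1$, (\ref{EQcrit}) applies to vectors tangent to $H_1$ or to $H_2$.

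It remains to consider a unit vector $v$ tangent to $B$, with radial and angular components $v_r$ and $v_\theta$. The angular component of $\xi$ is $(x\tanh y-y\tanh x)/\sqrt{x^2+y^2}$. It is a difference of two numbers of the same sign and of modulus at most $1$, so its modulus is at most $1$. Hence
\[
(q_1+q_2)(v,v)=1+2pv_r\langle\xi,v\rangle+2p^2v_r^2\geq1-2p|v_r||v_\theta|+2p^2v_r^2\geq\tfrac12 .
\]
Therefore $\Ric(v,v)=-\sum_i\dim(H_i)\,S_i(v,v)\leq-\frac12+(n-2)\epsilon\leq-\frac14$.
\end{proof}

\section{The three-sphere}\label{SECthree}

This section is devoted to the following result. Throughout, $C$ denotes absolute constants.

\begin{proposition}\label{PROPthree}
For every sufficiently large $L$, there is a smooth metric $g$ on $\Sp^3$ that contains a hyperbolic ball of radius $\log L$ and satisfies
\[
\cR^g\leq CL^{-2},\qquad\Ric^g\leq-g/2,\qquad\diam(g)\leq C\log L .
\]
\end{proposition}

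\begin{proof}[Proof of Theorem \ref{THMdiam}]
The diameter of this metric lies between $\log L$ and $C\log L$. After rescaling it to $1$, we have $\cR\leq CL^{-2}\log^2L$ and $\Ric\leq-\frac12\log^2L$. Take $L$ large.
\end{proof}

We call a metric \emph{pinched} if the eigenvalues of its curvature operator lie in $[-1.1,-0.9]$. We first build a pinched metric on $\Sp^3$ that is singular along a knot. We then remove a convex neighborhood of most of the knot, smooth the rest of it, and double.

\subsection{A pinched metric singular along a knot}\label{SECknot}

We use the upper half-space model $\{(x,t)\,:\,x\in\R^2,\ t>0\}$ of $\Hy^3$. For each unit square of the grid $\Z^2$, remove the open half-ball whose boundary hemisphere passes through the four vertices of the square. Hemispheres over adjacent squares are orthogonal, and those over diagonally adjacent squares are tangent. The remaining set $\Omega$ is thus a right-angled polyhedron containing $\{t\geq1\}$. Its faces and edges lie over those of the grid, and the points of $\Z^2$ are ideal vertices with square links.

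Let $N$ be a large integer, and let $G$ be the group generated by the half-turns about the vertical lines over $N\Z^2$. The quotient $E=\R^2/G$ is a flat sphere with four cone points of angle $\pi$. Let $O$ be the double of $\Omega/G$ along its boundary. We call the two copies of $\Omega/G$ the \emph{upper} and \emph{lower halves}. The space $O$ is a hyperbolic cone manifold with all cone angles equal to $\pi$. Its singular lines are the edges of $\Omega/G$ and the four vertical axes of each half.

Topologically, $O$ is $E\times\R$ with the grid vertices removed, that is, $\Sp^3$ minus a finite set. Each missing point is a cusp: there is a small cusp at each grid vertex of $E$, and a large cusp $t\to\infty$ in each half. Exactly four singular lines enter each cusp. (At a grid vertex lying on an axis, these are two edges and two axes.) Each cusp cross-section is therefore of the form $F/\pm1$, with $F$ a flat torus. We truncate the small cusps along horospheres of a fixed small Euclidean diameter, and the large ones at $t=N$. Only three isometry types of cross-section occur, and they do not depend on $N$.

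With the cusps as vertices, the singular lines form a connected four-valent graph. Choose an Euler circuit of this graph. It groups the four lines entering each cusp into two pairs. We now fill each cusp with a ball in which the paired lines are joined.

Choose a primitive vector, of large length $\ell$, in the lattice of $F$. In suitable linear coordinates $(\theta,z)$ this vector is $(2\pi,0)$, and the metric of the cusp lifts to
\[
dr^2+\tfrac14e^{2r}(d\theta^2+dz^2),\qquad r\leq r_\ell:=\log(\ell/\pi).
\]
Replace it by
\[
dr^2+\tfrac14(e^r-\chi e^{-r})^2d\theta^2+\tfrac14(e^r+\chi e^{-r})^2dz^2,\qquad0\leq r\leq r_\ell ,
\]
where $\chi$ is a fixed cutoff function of $r-r_\ell$, equal to $1$ for $r\leq r_\ell-2$ and to $0$ for $r\geq r_\ell-1$. This is a smooth metric on a solid torus, with curvature $-1+O(\ell^{-2})$. The map $(\theta,z)\mapsto(-\theta,-z)$ is an isometry. The quotient is a ball with two singular geodesic arcs, and each arc joins two cone points of $F/\pm1$ that differ by half the chosen vector. The pairing depends only on the class of this vector modulo $2$, so each of the three pairings is realized with $\ell$ arbitrarily large.

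We may also make the metric exactly hyperbolic near the two arcs. In Fermi coordinates along an arc, with normal variable $v$, the metric differs from the hyperbolic metric by $O(|v|^2)$. Both are invariant under $v\mapsto-v$, and they agree near the ends of the arc. Interpolate between them with a cutoff $\chi(|v|)$ of small support such that $|v|\chi'$ and $|v|^2\chi''$ are small. Up to an arbitrarily small error, the resulting curvature is a convex combination of the two curvatures.

We fix, once and for all, one pinched filling of this kind for each of the three cross-sections and each of the three pairings. Filling all the cusps of $O$ yields $\Sp^3$, with a pinched metric that is singular along a single knot $\Gamma$. Only nine fillings are used, $\Omega$ is periodic, and distinct vertical axes stay a definite distance apart for $t\leq N$. Hence there is $\rho_1\in(0,1/2]$, \emph{independent of $N$}, such that the $2\rho_1$-neighborhood of $\Gamma$ is an embedded solid torus whose metric is locally
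\begin{equation}\label{EQcone}
d\rho^2+\cosh^2\!\rho\,dz^2+\tfrac14\sinh^2\!\rho\,d\theta^2,\qquad\theta\in\R/2\pi\Z .
\end{equation}

\subsection{A ball with concave, almost flat boundary}\label{SECball}

Fix a smooth concave function $a_0$ on an interval $[0,s_0]$, equal to $\sin s$ on $[0,\pi/2]$, positive on $(0,s_0]$, and of slope $-1/2$ near $s_0$. Fix also a smooth convex function $a_*$ on $\R$, of slope $-1/2$ near $-\infty$, equal to $\sinh\rho_1$ near $+\infty$, and with $a_*''<\sinh\rho_1$. For $L$ large, let $a(s)=La_0(s/L)$ on $[0,Ls_0]$, and continue $a$ smoothly by a translate of $a_*$. Then
\begin{equation}\label{EQprofile}
|a'|\leq1\quad\mbox{and}\quad-CL^{-2}\leq a''/a<1 .
\end{equation}
In the half-plane with metric $d\rho^2+\cosh^2\!\rho\,dz^2$, consider the unit-speed curve
\[
\sinh\rho=a(s),\qquad z=1+\int_0^s\frac{\sqrt{1+a^2-a'^2}}{1+a^2},\qquad s\geq0 .
\]
It is a graph over $\{z\geq1\}$. Rotating it about the axis $\{\rho=0\}$ of $\Hy^3$ gives a smooth surface with metric $ds^2+a^2d\theta^2$. This surface begins as one half of a geodesic sphere, whose equator is $\{z=z_1,\ \sinh\rho=L\}$ for some $z_1$, and it ends as the cylinder $\{\rho=\rho_1\}$. Its principal curvatures $\kappa_1$ along the curve and $\kappa_2$ along the circles satisfy
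\[
\kappa_2=\frac{\sqrt{1+a^2-a'^2}}{a}>0,\qquad\kappa_1\kappa_2=1-\frac{a''}{a}>0,
\]
the second identity being the Gauss equation. So the surface is strictly convex. It remains so if the coefficient $\sinh\rho$ of $d\theta$ is replaced by any function of $\rho$ with positive derivative, since this changes neither $\kappa_1$ nor the sign of $\kappa_2$. Finally $z'\leq(1+a^2)^{-1/2}$, so the non-cylindrical part lies in $\{z<Z,\ \rho<Z\}$ for some $Z$ with $\log L\leq Z\leq C\log L$.

We now take $N=\lceil e^{4Z}\rceil$. About the axis $\{x=0\}$ of the upper half, the metric has the form (\ref{EQcone}) in the coordinates
\[
\sinh\rho=|x|/t,\qquad z=\tfrac12\log(|x|^2+t^2)-2Z-1 .
\]
The region $\mathcal Z=\{|z|\leq Z,\ \rho\leq Z\}$ lies in $\{t>2,\ |x|^2+t^2\leq N^2/16\}$, and is therefore embedded. Let $\mathcal B$ be the union of three pieces: the solid of revolution bounded by our surface in $\{1\leq z\leq Z\}$, its image under $z\mapsto-z$, and the $\rho_1$-tube about $\Gamma\setminus\mathcal Z$. Then $\mathcal B$ is a smoothly embedded ball, shaped like a knotted dumbbell. Consequently
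\[
X=\Sp^3\setminus\Int\mathcal B
\]
is also a ball. The only singularity left in $X$ is the segment $\{\rho=0,\ |z|\leq1\}$.

To remove it, fix a smooth nonincreasing function $\mu(u)$, equal to $1$ near $0$ and to $1/2$ for $u\geq1/2$, with $|u\mu'|+|u^2\mu''|\leq10^{-3}$. On $X\cap\{|z|\leq z_1,\ \sinh\rho\leq L\}$, replace (\ref{EQcone}) by
\[
d\rho^2+\cosh^2\!\rho\,dz^2+b(\rho)^2d\theta^2,\qquad b=\mu(u)\sinh\rho,\quad u=\frac{\sinh\rho}{L}.
\]
No point of $X$ has $|z|$ close to $z_1$ and $\sinh\rho\leq L/2$, so this defines a smooth metric on $X$. In the modified region, the eigenvalues of $\cR$ are $-1$ and
\[
-\frac{b'}{b}\tanh\rho=-1-\frac{u\mu'}{\mu},\qquad
-\frac{b''}{b}=-1-\frac{u\mu'}{\mu}-\frac{2u\mu'+u^2\mu''}{\mu}\coth^2\!\rho .
\]
For $L$ large, $\coth\rho\leq2$ on the support of $\mu'$. Hence the metric is pinched and $b'>0$.

On the two half-spheres of $\partial X$, the induced metric is now $ds^2+\mu(a/L)^2a^2d\theta^2$, which is $L^2$ times a fixed smooth metric. On the rest of $\partial X$, the Gauss curvature is $-a''/a$. By (\ref{EQprofile}), we have shown that \emph{$X$ is a smooth pinched ball whose boundary is strictly concave and has Gauss curvature at most $CL^{-2}$.} Here strict concavity means that the parallel surfaces expand in every direction as one moves into $X$.

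\begin{lemma}\label{LEMsize}
The ball $X$ has diameter at most $C\log L$, and its interior contains a hyperbolic ball of radius $\log L$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{LEMsize}]
Since $N\geq L^4$, the ball of radius $\log L$ centered at $x=(N/2,N/2)$, $t=2L$ in the lower half is embedded and disjoint from $\mathcal B$.

For the diameter, the point is that the lower half provides shortcuts around $\mathcal B$. Since $\rho_1$ is fixed, a path avoiding $\mathcal Z$ with endpoints in $X$ can be pushed off the $\rho_1$-tube at the cost of multiplying its length by $C$. For such paths we may therefore ignore the tube. We join every point of $X$ to the level $\{t=N\}$ of the lower half, which has bounded diameter, by a path of length at most $C\log N\leq C\log L$.

From a point of the lower half with $2\leq t\leq N$, move vertically. The layers $\{t\leq2\}$ of both halves and the small fillings lie within bounded distance of the level $\{t=2\}$ of the lower half. Each large filling lies within bounded distance of its boundary level $\{t=N\}$.

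It remains to move a point of the upper half with $2\leq t\leq N$ down to the level $\{t=2\}$. Let $|x|$ denote the distance in $E$ to the cone point $0$. If $|x|^2+t^2\leq N^2/4$, follow the curve on which $z$ and $\theta$ are constant and $\rho$ increases. It stays in $X$ and reaches $\{t=2\}$ within distance $\log N$. Otherwise, $|x|>N/4$ or $t>N/4$. In the first case, descend vertically, which avoids $\mathcal Z$. In the second, a horizontal path of bounded length avoiding $\mathcal Z$ brings us to the first case.
\end{proof}

\subsection{Doubling}

\begin{proof}[Proof of Proposition \ref{PROPthree}]
The double of $X$ is $\Sp^3$, and we have to smooth its metric along $\partial X$. Write the metric of $X$ near $\partial X$ as $dr^2+g_r$ with $0\leq r\leq\delta$, and let $U=\frac12g_r^{-1}\partial_rg_r$. For $\delta$ small, $U\geq c$ for some $c>0$ independent of $\delta$, and the Gauss curvature $K_r$ of $g_r$ is at most $\kappa:=CL^{-2}$.

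Fix a smooth even convex function $\psi_0$ on $[-1,1]$, equal to $|r|$ near $\pm1$, with $\psi_0''>0$ wherever $|\psi_0'|<1$. Set $\psi(r)=\delta\psi_0(r/\delta)$. For $\delta$ small, $c\psi''\geq1$ wherever $|\psi'|\leq0.9$. On the collar $\{|r|\leq\delta\}$ of the double, we use the metric $dr^2+g_{\psi(r)}$.

Let $\tilde\cR$ be its curvature operator, viewed as a bilinear form. Let $\alpha=\partial_r\wedge v$, and let $\beta$ be a bivector tangent to the level surface. The shape operator of the level is $\psi'U$, so (\ref{EQlevels}) gives
\begin{align*}
\tilde\cR(\alpha,\alpha)&=\psi'^2\cR(\alpha,\alpha)-\psi''\langle Uv,v\rangle,\\
\tilde\cR(\alpha,\beta)&=\psi'\cR(\alpha,\beta),\\
\tilde\cR(\beta,\beta)&=\psi'^2\cR(\beta,\beta)+(1-\psi'^2)K_{\psi}|\beta|^2,
\end{align*}
where the right-hand sides are evaluated in $X$ at the level $\psi(r)$. By pinching,
\[
2|\tilde\cR(\alpha,\beta)|\leq0.2|\psi'||\alpha||\beta|\leq0.1|\alpha|^2+0.1\psi'^2|\beta|^2 .
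\]
It follows that
\[
\tilde\cR(\alpha+\beta,\alpha+\beta)\leq-\bigl(0.9\psi'^2+c\psi''-0.1\bigr)|\alpha|^2+\kappa|\beta|^2\leq-0.6|\alpha|^2+\kappa|\beta|^2 .
\]
Thus $\tilde\cR\leq\kappa$. Every vector lies in a plane containing $\partial_r$, so $\Ric\leq-0.6+\kappa\leq-1/2$ for $L$ large. Outside the collar, the metric is pinched. As $\delta\to0$, the smoothed metric converges uniformly to the doubled metric, and Lemma \ref{LEMsize} gives the remaining assertions.
\end{proof}

\section{Proof of Theorem \ref{THMmain}}\label{SECproof}

If $g$ is admissible, then $g/4$ satisfies the conclusion of the theorem with $4\epsilon$ in place of $\epsilon$. It therefore suffices to find a complete admissible metric on $M$.

Suppose first that $M$ is not compact. Exhaust it by compact connected submanifolds $W_i\subset\Int W_{i+1}$ of codimension $0$ such that $M\setminus\Int W_i$ has no compact component, and fix $o\in\Int W_1$. Proposition \ref{PROPhandles} gives, inductively, good metrics $g_i$ on $\Int W_i$ such that $g_{i+1}=g_i$ on $W_{i-1}$ and on the closed $g_i$-ball of radius $i$ about $o$, which is compact. These metrics converge to a complete admissible metric on $M$.\\

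For closed manifolds, we consider the following property, for $3\leq k\leq n$:\\

\noindent$(P_k)$ For every $R_0>0$, the standard sphere $\Sp^k$ has an admissible metric containing a hyperbolic ball of radius $R_0$.\\

\begin{lemma}\label{LEMnecks}
Assume $(P_k)$. Then every closed connected $k$-manifold $M$ has an admissible metric. Moreover, let $w>0$, and let $H_0,\ldots,H_q$ be disjoint closed two-sided hypersurfaces of $M$, with metrics $h_j$ satisfying $\cR^{h_j}\leq\epsilon$. Then the metric can be chosen so that the $H_j$ have disjoint neighborhoods isometric to $\cT^1_w(H_j,h_j)$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{LEMnecks}]
Let $W_0$ be a union of disjoint closed tubular neighborhoods of the $H_j$, with the good metrics $\cT^1(H_j,h_j)$ on their interiors. Let $W$ be $M$ minus one small open ball in each component of $M\setminus W_0$. By Proposition \ref{PROPhandles} and Lemma \ref{LEMinfinity}, $\Int W$ has a good metric that contains the $\cT^1_w(H_j,h_j)$ and equals $d\rho^2+\sinh^2\!\rho\,g_{\Sp^{k-1}}$, $\rho\geq R$, on each end. Cut each end along $\{\rho=R+1\}$. Glue in the complement of a hyperbolic ball of radius $R+1$ lying concentrically inside a larger one in a sphere given by $(P_k)$. The result is a connected sum of $M$ with standard spheres, hence is $M$.
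\end{proof}

Applying the lemma to boundaries of disjoint balls in $\Sp^k$, and cutting along $H_0$, we obtain:\\

\noindent$(D_k)$ Let $q\geq0$, $w>0$, and let $h$ be a round metric on $\Sp^{k-1}$ of curvature at most $\epsilon$. Then $D^k$ has an admissible metric with a boundary collar $dy^2+\cosh^2\!y\;h$, $0\leq y\leq w$, and with $q$ copies of $\cT^1_w(\Sp^{k-1},h)$, disjoint from each other and from the collar.\\

Property $(P_3)$ follows from Proposition \ref{PROPthree}. We shall prove $(P_6)$, and then that $(P_k)$ implies $(P_{k+2})$. This gives $(P_n)$ for $n=3$ and for all $n\geq5$, and Theorem \ref{THMmain} then follows from Lemma \ref{LEMnecks}.

\subsection{Proof of $(P_6)$}

Fix $R_0$. Let $(H_1,h_1)$ and $(H_2,h_2)$ be round $2$-spheres of curvature $\epsilon$. Let $R\geq1$ be given by Proposition \ref{PROPreplace} for $W=D^2\times H_1\times H_2$, and let $w,\lambda$ be given by Proposition \ref{PROPcorner}. Equip $D^3$ with the metric of $(D_3)$ for $h=\lambda^2h_1$, and consider the double of $D^3\times D^3$, which is $\Sp^6$.

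The doubled product metric is smooth and admissible away from the corner $H_1\times H_2$. The double of a quadrant is $\R^2/\pm1$, so near the corner the metric is (\ref{EQmodel}) with $Q=\R^2/\pm1$ and $|x|,|y|\leq w$. Proposition \ref{PROPcorner} replaces it by a smooth admissible metric containing $\cT^2_R(H_1\times H_2,h_1+h_2)$. Replacing this tube with $W$ does not change the manifold, and it creates a hyperbolic ball of radius $R_0$.

\subsection{Proof that $(P_k)$ implies $(P_{k+2})$}

We repeat this construction with a hyperbolic surface as first factor. We need the following lemma, which is proved in Appendix \ref{APPsurface}.

\begin{lemma}\label{LEMsurface}
Given $\ell,w>0$, there is a compact connected orientable hyperbolic surface $(\Sigma,\sigma)$ with the following properties.
\begin{itemize}
\item[(i)] The boundary is a single geodesic of length $\ell$, with an embedded collar of width $w$.
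\item[(ii)] Let $\gamma\subset\Int\Sigma$ be any nonseparating simple closed curve. There is a smooth path of hyperbolic metrics, all equal to $\sigma$ near $\partial\Sigma$, from $\sigma$ to a metric in which $\gamma$ is a geodesic of length $\ell$ with an embedded collar of width $w$ on each side, contained in $\Int\Sigma$.
\end{itemize}
\end{lemma}

Fix $R_0$. Let $(H_1,h_1)$ be the circle of length $2\pi$, and let $(H_2,h_2)$ be the round sphere $\Sp^{k-1}$ of curvature $\epsilon$. Set $W=D^2\times H_1\times H_2$, and let $W'$ be obtained from $W$ by surgery on a circle $\{0\}\times H_1\times\{\mathrm{pt}\}$. Choose $R\geq1$ such that Proposition \ref{PROPreplace} applies to both $W$ and $W'$, and let $w,\lambda$ be given by Proposition \ref{PROPcorner}.

Let $(\Sigma,\sigma)$ be given by Lemma \ref{LEMsurface} for $\ell=2\pi\lambda$ and $w$. Present $\Sigma$ as a disc with $q$ bands, and let $\gamma_j$ be a simple closed curve that runs once over the $j$-th band and over no other. It is nontrivial in homology and $\partial\Sigma$ is connected, so it is nonseparating. Let $(\sigma_{j,s})_{s\in[0,1]}$ be the path that Lemma \ref{LEMsurface} (ii) associates with $\gamma_j$.

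Fix a smooth function $\chi:\R\to[0,1]$ equal to $1$ near $(-\infty,0]$ and to $0$ near $[1,\infty)$. For $T>0$, consider on $\Sigma\times[-w-T,w+T]\times H_2$ the metric
\begin{equation}\label{EQslow}
\sigma_{j,\chi((|y|-w)/T)}+dy^2+\lambda^2\cosh^2\!y\;h_2 .
\end{equation}
For $|y|\leq w$, it is a product of admissible metrics. For $|y|\geq w$, view it as a warped product with fiber $H_2$ and warping function $f=\lambda\cosh y$. By (\ref{EQlevels}), the curvature of the base differs from that of $\Hy^2\times\R$ by $O(1/T)$, and
\[
\nabla^2f/f=dy^2+\tanh y\,\nabla^2y=dy^2+O(1/T).
\]
By (\ref{EQwarp}), the curvature of (\ref{EQslow}) is therefore within $O(1/T)$ of that of the product of $\Hy^2$ with $\cT^1(H_2,\lambda^2h_2)$. For $|y|\geq w\geq1$, this product has $\cR\leq0$ and $\Ric\leq-1$. We fix $T$ so large that (\ref{EQslow}) is admissible for every $j$.

Only now do we choose the second factor. Let $(D,g_D)$ be the disc given by $(D_k)$, with $h=\lambda^2h_2$, with $q$ tubes, and with width $w+T$. Equip $\Sigma\times D$ with the metric (\ref{EQslow}) over the $j$-th tube, and with $\sigma+g_D$ elsewhere. This metric is smooth and admissible, and it equals $\sigma+g_D$ near the boundary. We double $\Sigma\times D$ and make two kinds of modification, in pairwise disjoint regions.

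Near the corner $\partial\Sigma\times\partial D$, the doubled metric is (\ref{EQmodel}) with $Q=\R^2/\pm1$. As before, Propositions \ref{PROPcorner} and \ref{PROPreplace} make it smooth and admissible, without changing the manifold, and create a hyperbolic ball of radius $R_0$.

In one copy of $\Sigma\times D$, consider the product of the collar of $\gamma_j$ with the part $\{|y|\leq w\}$ of the $j$-th tube. There the metric is (\ref{EQmodel}) with $Q=\R^2$. We apply Proposition \ref{PROPcorner}, and then use Proposition \ref{PROPreplace} to replace the resulting tube with $W'$. This performs a surgery on a circle $\gamma_j\times\{y_j\}$, where $y_j$ is a point of the $j$-th tube.

It remains to identify the admissible manifold we have built. The double of $\Sigma\times D$ is the boundary of $\Sigma\times D\times[0,1]$, with corners rounded, and the latter is a $(k+3)$-ball with one $1$-handle for each band of $\Sigma$. The circle $\gamma_j\times\{y_j\}$ meets the belt sphere of the $j$-th handle transversally in one point, and it misses the other belt spheres. Hence $2$-handles attached along these circles, with any framings, cancel all the $1$-handles \cite{Milnor}. The result of our surgeries is thus the boundary of $D^{k+3}$, which is the standard sphere $\Sp^{k+2}$. This proves $(P_{k+2})$, and the proof of Theorem \ref{THMmain} is complete.

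\begin{remark}\label{REMfour}
The induction does not reach dimension $4$, since $(P_2)$ is false by the Gauss--Bonnet theorem. There may be a real obstruction in this dimension. A closed $4$-manifold with $\sec\leq0$ has nonnegative Euler characteristic, and Connell, Ruan and Wang \cite{CRW} proved that it cannot be zero if moreover $\Ric<0$. We do not know whether the Euler characteristic remains positive under $\Ric\leq-1$ and $\sec\leq\epsilon$ for small $\epsilon$, nor whether $(P_4)$ holds for every $\epsilon$.
\end{remark}

\appendix

\section{Curvature formulas}\label{APPformulas}

We collect the standard formulas used above; see for instance \cite{Petersen}.

For a multiply warped product $g_B+\sum_if_i^2h_i$ on $B\times\prod_iH_i$, where the $f_i$ are positive functions on $B$, the curvature operator is block diagonal, with blocks
\begin{equation}\label{EQwarp}
\begin{array}{ll}
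\cR^{g_B}&\mbox{on }\Lambda^2TB,\\[2pt]
-(\nabla^2f_i/f_i)\otimes\mathrm{Id}&\mbox{on }TB\wedge TH_i,\\[2pt]
-\langle\nabla\log f_i,\nabla\log f_j\rangle\,\mathrm{Id}&\mbox{on }TH_i\wedge TH_j,\ i\neq j,\\[2pt]
f_i^{-2}\bigl(\cR^{h_i}-|\nabla f_i|^2\,\mathrm{Id}\bigr)&\mbox{on }\Lambda^2TH_i .
\end{array}
\end{equation}
In particular, $TB$ and the $TH_i$ are mutually orthogonal for the Ricci tensor.

For $g=\bar g/t^2$ and a $\bar g$-orthonormal pair $e_1,e_2$,
\begin{equation}\label{EQconf}
\sec^g(e_1,e_2)=t^2\sec^{\bar g}(e_1,e_2)+t\bigl(\bar\nabla^2t(e_1,e_1)+\bar\nabla^2t(e_2,e_2)\bigr)-|dt|^2_{\bar g}.
\end{equation}

For $g=dr^2+g_r$, set $U=\frac12g_r^{-1}\partial_rg_r$. If $v$ is a vector and $\beta$ a bivector tangent to a level of $r$, then
\begin{equation}\label{EQlevels}
\begin{aligned}
\cR(\partial_r\wedge v,\partial_r\wedge v)&=-\langle(\partial_rU+U^2)v,v\rangle,\\
\cR(\partial_r\wedge v,\beta)&=\pm\langle(d^{\nabla}U)(\beta),v\rangle,\\
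\cR(\beta,\beta)&=\cR^{g_r}(\beta,\beta)-\langle(\Lambda^2U)\beta,\beta\rangle .
\end{aligned}
\end{equation}
Here $d^\nabla$ is the exterior covariant derivative of $g_r$, and the sign depends only on conventions.

\section{Proof of Lemma \ref{LEMsurface}}\label{APPsurface}

Take a closed orientable hyperbolic surface with a nonseparating simple closed geodesic $c$ of length $\ell$. By a theorem of Scott \cite{Scott}, every compact subset of the covering associated with a finitely generated subgroup of a surface group embeds in some intermediate finite covering. Apply this to the $(w+1)$-neighborhood of the core of the annular covering associated with $c$. We obtain a finite covering in which $c$ has a lift of length $\ell$, with an embedded collar of width $w+1$ on each side. This lift is nonseparating, because it projects to a nonzero homology class. Cutting along it gives a connected surface $S$ with two boundary geodesics of length $\ell$, which have disjoint collars of width $w+1$.

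Attach three copies of $S$, each along one boundary geodesic, to the three cuffs of a hyperbolic pair of pants with cuff lengths $\ell$. Then glue two of the three free boundary geodesics to each other, respecting orientations. The resulting surface $(\Sigma,\sigma)$ satisfies (i) and has genus at least $2$. The last gluing produces a nonseparating geodesic $\gamma_0$ of length $\ell$, with a collar of width $w$ on each side contained in $\Int\Sigma$.

Let $\gamma$ be any nonseparating simple closed curve. There is a diffeomorphism $\varphi$, equal to the identity near $\partial\Sigma$, with $\varphi(\gamma)=\gamma_0$. Moreover, $\varphi$ is isotopic, relative to a neighborhood of $\partial\Sigma$, to a product of Dehn twists about nonseparating curves \cite{FM}. It suffices to join $\sigma$ to $\varphi^*\sigma$ by a path of hyperbolic metrics that is constant near $\partial\Sigma$.

Isotopies provide such paths. So do Dehn twists. Indeed, given a hyperbolic metric and a nonseparating curve, let $(\rho,\theta)$ be Fermi coordinates on a thin collar of its geodesic representative, with $\theta\in\R/2\pi\Z$. Let $\chi(\rho)$ pass from $0$ to $1$ across the collar. For $s\in[0,1]$, pull the metric back on the collar by
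\[
(\rho,\theta)\mapsto(\rho,\theta\pm2\pi s\chi(\rho)).
\]
This map is an isometry near both ends of the collar. We thus get a smooth path of hyperbolic metrics on $\Sigma$, ending at the pullback of the given metric by the twist. Concatenating these paths, each reparametrized to be constant near its ends, proves (ii).

\end{document}
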